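# Hwang–Mok rigidity of cominuscule homogeneous varieties in all characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hwang and Mok showed that an irreducible compact Hermitian symmetric space has no nontrivial smooth Kähler degeneration. Gutt proved an analogue for cominuscule homogeneous varieties in characteristic $p$, provided $p$ exceeds a bound depending on the variety and on a very ample sheaf on the family. We give a short proof of Gutt's theorem which needs no such bound and works over any discrete valuation ring. It also covers every $G/P$ of Picard number one with $G$ simply laced and $P$ reduced. A degeneration defines a non-archimedean metric on the cone over $G/P$. We examine this metric on linear subspaces and quadrics, and deduce by a Weyl group argument that it is a translate of the standard one.

# 1. Introduction

## 1.1. Overview of the work of Hwang, Mok and Gutt

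The cominuscule homogeneous varieties are the Grassmannians, the quadrics, the Lagrangian and maximal orthogonal Grassmannians, the Cayley plane and the Freudenthal variety. Over $\mathbb C$ they are the irreducible compact Hermitian symmetric spaces, and their rigidity was established in [HM98].

**Theorem (Hwang–Mok).** *If the nonzero fibres of a smooth proper family over the disc are isomorphic to a cominuscule variety $G/P$, and the central fibre is Kähler, then the central fibre is isomorphic to $G/P$.*

A series of papers ending with [HM05] extended this to the other complex rational homogeneous spaces of Picard number one. The one exception is $B_3/P_2$, which does degenerate [PP]. These proofs study the variety of minimal rational tangents at a general point of the central fibre.

Gutt [Gu] carried the method to an algebraically closed field of characteristic $p>0$. He considers smooth projective families over a discrete valuation ring with geometric generic fibre $G/P$. He calls $G/P$ *$d$-rigid* if such a family is isotrivial whenever $\mathcal O_{G/P}(d)$ extends to a very ample sheaf on it.

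**Theorem (Gutt).** *A cominuscule variety $G/P$ is $d$-rigid when $p$ exceeds an explicit bound depending on $G/P$ and $d$.*

His proof has four stages.

1. The space of minimal curves through the generic point of the special fibre is shown to be smooth, and is identified by induction.
2. Its tangent directions are shown to span the tangent space, by means of a purely inseparable quotient.
3. The associated family of formal arcs is identified with that of $G/P$.
4. This formal identification is made global by an algebraic version of the Cartan–Fubini extension theorem of [HM01].

The bound on $p$ excludes inseparability in the first two stages.

## 1.2. Main results

We prove the following, restated as Theorem 4.4.1.

**Theorem.** *Let $Y=G/P$, with $P$ a maximal reduced parabolic subgroup. Suppose that $Y$ is cominuscule or that $G$ is simply laced. Then a smooth projective family over any discrete valuation ring, with geometric generic fibre $Y$, is isotrivial.*

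In particular, cominuscule varieties are $d$-rigid for all $d$ and all $p$. The proof uses none of the four stages above, and no result of the works just cited. It never differentiates a family of curves, so separability is not an issue.

Chapter 2 attaches to a family a function $N$ on the cone over its generic fibre. This function determines the family, and it is a norm on every linear subspace of the cone. The main lemma there is a case of Fujita's results on $\Delta$-genus zero [Fj], and we include a proof.

Chapter 3 recognises the standard $N$ from conditions involving two simple roots at a time. The model for this is the characterisation of $G/B$ by its $\mathbb P^1$-fibrations, due to Occhetta, Solá Conde, Watanabe and Wiśniewski [OSWW], which has been applied to recognition and rigidity problems in [OSW, WW]. Our statement concerns metrics rather than varieties and is much easier. The monotonicity in its proof is that of Arthur's positive orthogonal sets [Ar], or of pseudo-Weyl polytopes [Ka].

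Chapter 4 verifies the conditions. In the simply laced case, the only geometric input is that the two rulings of a cone over a Segre variety have different numerical classes. Separating such rulings by intersection theory is an idea from the Grassmannian case of [HM98] and [Gu]. For Lagrangian Grassmannians, the input is that the square of the hyperplane class is divisible by two.

## 1.3. Further directions

The recognition theorem of Chapter 3 holds for all root systems. One may therefore try to apply it to the remaining varieties of Picard number one in types $B$, $C$, $F_4$ and $G_2$. The example of $B_3/P_2$ shows that its hypotheses cannot always be verified. We do not treat these cases.

## 1.4. Conventions and notation

Until Section 4.4, $R$ is a complete discrete valuation ring with algebraically closed residue field $k$, uniformiser $\pi$, fraction field $F$ and absolute value $|\cdot|$. The characteristics are arbitrary. Subscripts $F$ and $0$ on an $R$-scheme denote its generic and special fibres. The space $\mathbb P(E)$ parametrises lines in $E$.

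We take $G$ to be a split reductive group over $\mathbb Z$ with irreducible root system, simply connected derived group, and centre a torus. Examples are $\mathrm{GL}_n$ and $\mathrm{GSp}_{2n}$. Such a group exists for each root system, and the choice does not affect $G/P$. Fix a Borel subgroup $B=TU$, with simple roots $\alpha_i$. By the condition on the centre, the values $\alpha_i(t)\in F^*$ of an element $t\in T(F)$ can be prescribed arbitrarily.

Let $\phi_i:\mathrm{SL}_2\to G$ correspond to $\alpha_i$. Let $\epsilon_1,\epsilon_2$ be the standard basis of $F^2$, and put
$$s=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad u^-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad \dot s_i=\phi_i(s).$$
For $w$ in the Weyl group, $\dot w$ is a product of the $\dot s_i$ representing $w$. It is unique up to $T(R)$. The longest element is $w_0$. A function on $G(F)$ is *$i$-invariant* if it is invariant under right multiplication by $\phi_i(\mathrm{SL}_2(F))$.

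Let $P\supset B$ be the maximal parabolic attached to a node $o$ of the Dynkin diagram. The ample generator $\mathcal O(1)$ embeds $Y=G/P$ in $\mathbb P(V)$, where $V$ is a $G$-module with a primitive highest weight vector $v$. For $i\ne o$, the group $\phi_i(\mathrm{SL}_2)$ fixes $v$. We write
$$\hat Y=F^*\cdot G(F)v$$
for the set of nonzero vectors over $Y(F)$.

Besides textbook facts on reductive groups and projective varieties, we use the following.

* If $\varpi$ is a flat projective morphism of Noetherian schemes and $\mathcal F$ is a vector bundle on its source, then $R\varpi_*\mathcal F$ is perfect. The line bundle $\det R\varpi_*\mathcal F$ commutes with arbitrary base change [KM].
* For $X$ smooth and projective over $R$, specialisation is a homomorphism of Chow rings $A^*(X_F)\to A^*(X_0)$, compatible with Chern classes of bundles on $X$ [Fu, §20.3].
* A smooth quadric over $R$ is split [Dl].
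* The group scheme $\underline{\mathrm{Aut}}(Y)$ is smooth. For the three-dimensional quadric $\mathrm{LG}(2,4)$ it is $\mathrm{PGSp}_4$ [Dm].

# 2. Technical tools

## 2.1. Norms

**Definition.** A *norm* on a finite-dimensional $F$-vector space is a function which, in some basis, has the form $\|x\|=c\max_m|x_m|$ with $c>0$ real.

Equivalently, it is positive away from $0$, homogeneous and ultrametric, and its nonzero values lie in one coset of $|F^*|$. Indeed, since $F$ is complete, the balls about $0$ of such a function are lattices (cf. [GI]).

Norms induce norms on subspaces and quotients, and the distance from a vector to a subspace is attained. We define the *area*
$$\|a\wedge b\|=\|a\|\cdot\operatorname{dist}(b,Fa).$$
It is $c^2$ times the largest absolute value of a $2\times2$ minor of $(a,b)$. Hence it depends only on $a\wedge b$, is symmetric in $a,b$, and is at most $\|a\|\,\|b\|$.

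## 2.2. Models and their metrics

**Definition.** A *smooth model* of $Y$ is a smooth projective $R$-scheme $X$ with an identification $X_F=Y_F$.

Such an $X$ is regular, and $X_0$ is an integral principal divisor. Thus $\operatorname{Pic}X=\operatorname{Pic}Y_F=\mathbb Z$. The extension $\mathcal L$ of $\mathcal O(1)$ is ample, because any ample sheaf on $X$ is a positive power of it. We fix an identification $\mathcal L_F=\mathcal O(1)$.

For $y\in\hat Y$, the point $[y]$ extends to a section of $X$. The pullback of $\mathcal L^{-1}$ by this section is a lattice $Ry'$ in the line $Fy$. Writing $y=cy'$, set $N(y)=|c|$. We call the homogeneous function $N:\hat Y\to|F^*|$ the *metric* of $X$, and put $N(0)=0$. The metric $N_{\rm st}$ of the model $Y_R$ equals $1$ on $G(R)v$.

Composing the identification $Y_F\to X_F$ with $g\in G(F)$ replaces $N$ by $N\circ g$.

**Lemma 2.2.1.** *Smooth models with proportional metrics are isomorphic.*

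*Proof.* After rescaling the identification $\mathcal L_F=\mathcal O(1)$, the metrics are equal. Since $\mathcal L$ is ample, it suffices to show that
$$H^0(X,\mathcal L^m)=\{f\in H^0(Y_F,\mathcal O(m)) : |f(y)|\le N(y)^m\text{ for all }y\in\hat Y\}.$$
The inclusion $\subset$ is clear. If $f$ is not in the left side, write $f=\pi^{-a}f'$, where $a>0$ and $f'\in H^0(X,\mathcal L^m)$ is nonzero at some point of $X_0(k)$. By Hensel's lemma this point lifts to a section, with generic point $[y]$. Then $|f(y)|=|\pi|^{-a}N(y)^m>N(y)^m$. ∎

## 2.3. Limits of linear spaces and quadrics

Let $X$ be a smooth model. Degrees are taken with respect to $\mathcal L$.

**Lemma 2.3.1.** *Let $Z\subset Y_F$ be a linear space or a smooth quadric, of dimension $n\ge1$ and degree $e\in\{1,2\}$. Suppose that every $n$-dimensional subvariety of $X_0$ has degree at least $e$. Let $\mathcal Z$ be the normalisation of the closure of $Z$ in $X$. Then $\mathcal L$ identifies $\mathcal Z$ with $\mathbb P^n_R$ if $e=1$, and with a quadric hypersurface in $\mathbb P^{n+1}_R$ if $e=2$.*

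*Proof.* The scheme $\mathcal Z$ is flat over $R$ and finite over $X$. Its special fibre has degree $e$, and each component has degree at least $e$. So $\mathcal Z_0$ is irreducible and generically reduced. It has no embedded points since $\mathcal Z$ is normal, and is therefore integral.

The free module $H^0(\mathcal Z,\mathcal L)$ has rank $n+e$, and its reduction modulo $\pi$ injects into $H^0(\mathcal Z_0,\mathcal L)$. Let $Z'\subset\mathcal Z_0\times\mathbb P^{n+e-1}_k$ be the blow-up of the base scheme of this linear system. On $Z'$ we have $H=M+D$, where $H$ and $M$ are the pullbacks of $\mathcal L$ and of the hyperplane class, and $D$ is the effective exceptional divisor. Both $H$ and $M$ are nef, and $H+M$ is ample.

The image $Z''$ of $Z'$ in $\mathbb P^{n+e-1}_k$ lies in no hyperplane, so its degree exceeds its codimension. With $m=\dim Z''\le n$, we get
$$e=H^n\ \ge\ H^{n-1}M\ \ge\ \cdots\ \ge\ H^{n-m}M^m\ \ge\ \deg Z''\ \ge\ n+e-m.$$
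The penultimate inequality holds because $H$ is ample on the fibres of $Z'\to Z''$. It follows that $m=n$ and that equality holds throughout. Thus $D\cdot H^aM^{n-1-a}=0$ for all $a$. Hence $D\cdot(H+M)^{n-1}=0$, so $D=0$ and there are no base points.

We obtain a morphism $\mathcal Z\to\mathbb P_R^{n+e-1}$. It is finite since $\mathcal L$ is ample, and birational onto its image. If $e=1$, the image is $\mathbb P^n_R$. If $e=2$, the image is a flat quadric with smooth generic fibre. Its special fibre is supported on $Z''$, so is not a double hyperplane, and is therefore reduced. This quadric is then normal by Serre's criterion. In both cases a finite birational morphism onto a normal scheme is an isomorphism. ∎

**Corollary 2.3.2.** *Let $E$ be a nonzero linear subspace of $\hat Y\cup\{0\}$. Then $N|_E$ is a norm. If $\Lambda$ is its unit ball, the inclusion $\mathbb P(E)\subset X_F$ extends uniquely to a morphism $\mathbb P(\Lambda)\to X$.*

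*Proof.* For $\dim E=1$ this is the definition of $N$. Otherwise apply the Lemma with $e=1$, where its hypothesis is automatic. It gives $(\mathcal Z,\mathcal L)=(\mathbb P(\Lambda),\mathcal O(1))$ for the lattice $\Lambda=H^0(\mathcal Z,\mathcal L)^\vee\subset E$. The sections of $X$ defining $N|_E$ factor through $\mathcal Z$, so $N|_E$ is the norm defined by $\Lambda$. ∎

# 3. The recognition theorem

## 3.1. Round systems

The next definition describes metrics on the relative tangent bundles of the $\mathbb P^1$-fibrations of $G/B$. We phrase it in terms of functions on the group.

**Definition.** A *round system* is a family of functions $\rho_i:G(F)\to|F^*|$, one for each node, with the following properties.

* **(R0)** $\rho_i(gb)=\rho_i(g)\,|\alpha_i(b)|$ for $b\in B(F)$.
* **(R1)** For each $g$ and $i$ there is a norm on $F^2$ such that, for all $x\in \mathrm{SL}_2(F)$,
$$\rho_i(g\phi_i(x))=\|x\epsilon_1\|^2/\|\epsilon_1\wedge\epsilon_2\|.$$
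* **(R2)** For each ordered pair $(i,j)$ of distinct nodes, $\rho_j^2\,\rho_i^{-\langle\alpha_j,\alpha_i^\vee\rangle}$ is $i$-invariant.

Along a subdiagram of type $A$, such functions come from linear algebra. Let $J=(i_1,\dots,i_l)$ be the consecutive nodes of a subdiagram of type $A_l$. Let $P_J\supset B$ be the parabolic whose Levi factor has diagram $J$.

**Definition.** A *standard module* for $J$ is a $P_J$-module $E$ over $F$ with a basis of weight vectors $v_0,\dots,v_l$ such that:

* $B$ acts by upper triangular matrices;
* $\phi_{i_m}(x)$ acts on $(v_{m-1},v_m)$ as $x$ acts on $(\epsilon_1,\epsilon_2)$, and fixes the other basis vectors.

**Lemma 3.1.1.** *Let $E$ be a standard module for $J$. Suppose given norms $\|\cdot\|_g$ on $E$, for $g\in G(F)$, with $\|z\|_{gg'}=\|g'z\|_g$ for $g'\in P_J(F)$. Let $d_m(g)$ be the distance for $\|\cdot\|_g$ from $v_m$ to the span of $v_0,\dots,v_{m-1}$. Then $d_{m-1}d_m$ is $i_m$-invariant, and the functions*
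$$\rho_{i_m}=d_{m-1}/d_m\qquad(1\le m\le l)$$
*satisfy (R0)–(R2) for the nodes of $J$.*

*Proof.* Each $\rho_{i_m}(g)$ is a ratio of values of one norm, so lies in $|F^*|$. The weights of $v_{m-1}$ and $v_m$ differ by $\alpha_{i_m}$, which gives (R0).

Put $i=i_m$. Give $F^2=\operatorname{span}(v_0,\dots,v_m)/\operatorname{span}(v_0,\dots,v_{m-2})$ the norm induced by $\|\cdot\|_g$. Then
$$d_{m-1}(g\phi_i(x))=\|x\epsilon_1\|,\qquad (d_{m-1}d_m)(g\phi_i(x))=\|\epsilon_1\wedge\epsilon_2\|.$$
This proves (R1) and the $i$-invariance of $d_{m-1}d_m$. The functions $d_a$ with $a\ne m-1,m$ are also $i$-invariant. So (R2) is immediate when $j$ is not adjacent to $i$. For the two neighbours it follows from
$$\rho_{i_{m+1}}^2\rho_{i_m}=\frac{d_{m-1}d_m}{d_{m+1}^2},\qquad \rho_{i_{m-1}}^2\rho_{i_m}=\frac{d_{m-2}^2}{d_{m-1}d_m}.\qquad ∎$$

## 3.2. Recognition

Let $\Gamma\subset G(R)$ be the subgroup generated by the $\phi_i(\mathrm{SL}_2(R))$. We recall the Iwasawa decomposition
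$$G(F)=\Gamma B(F).$$
Since $\mathrm{SL}_2(R)$ is transitive on $\mathbb P^1(F)$, we have $P_{(i)}(F)=\phi_i(\mathrm{SL}_2(R))B(F)$. Thus $\Gamma B(F)$ is stable under right multiplication by each $P_{(i)}(F)$, and these groups generate $G(F)$.

**Theorem 3.2.1.** *For any round system there is $g_0\in G(F)$ such that every $\rho_i$ equals $1$ on $g_0\Gamma$.*

*Proof.* Define $h(g)$ in the real span of the coroots by the equations $\alpha_j(h(g))=\log\rho_j(g)$. By (R0), $h$ is right invariant under $T(R)$ and $U(F)$. Condition (R2) says that
$$h(g\phi_i(x))-h(g)=\tfrac12\log\frac{\rho_i(g\phi_i(x))}{\rho_i(g)}\cdot\alpha_i^\vee,\tag{1}$$
as one sees by applying each $\alpha_j$. Taking $x=s$ and using (R1), we obtain
$$h(g\dot s_i)=s_ih(g)+c_i(g)\,\alpha_i^\vee,\qquad c_i(g)=\log\frac{\|\epsilon_1\|\,\|\epsilon_2\|}{\|\epsilon_1\wedge\epsilon_2\|}\ge0.\tag{2}$$
Call $g$ *good* if $h(g\dot w)=0$ for all $w$ in the Weyl group.

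*Step 1: if $h(g)=h(g\dot w_0)=0$, then $g$ is good.* Put $\mu_w=w\,h(g\dot w)$. By (2),
$$\mu_w-\mu_{ws_i}=c_i(g\dot w)\,w\alpha_i^\vee.$$
Along a reduced word for $w_0$, these differences are nonnegative multiples of positive coroots. Their sum is $\mu_1-\mu_{w_0}=0$, so all of them vanish. Every $w$ is an initial segment of some reduced word for $w_0$. Hence $\mu_w=0$ for all $w$.

*Step 2: a good element exists.* Suppose $h(g)=0$, and fix $i$. The norm in (R1) satisfies $\|\epsilon_1\|^2=\|\epsilon_1\wedge\epsilon_2\|$, that is, $\operatorname{dist}(\epsilon_2,F\epsilon_1)=\|\epsilon_1\|$. Choose $t\in F$ with $\|t\epsilon_1+\epsilon_2\|=\|\epsilon_1\|$. Then $\rho_i(g\phi_i(u(t)s))=1$, and (1) gives $h(g\phi_i(u(t)s))=0$.

By (R0) there is $g\in T(F)$ with $h(g)=0$. Starting from it, apply the preceding construction along a reduced word $w_0=s_{i_1}\cdots s_{i_r}$. We find that $h$ vanishes at an element
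$$g\,\phi_{i_1}(u(t_1))\dot s_{i_1}\cdots\phi_{i_r}(u(t_r))\dot s_{i_r}=g\,u'\,\dot w_0.$$
Here $u'\in U(F)$, because the roots $s_{i_1}\cdots s_{i_{m-1}}\alpha_{i_m}$ are positive. Also $h(gu')=h(g)=0$. By Step 1, $g_0=gu'$ is good.

*Step 3: good elements are stable under right multiplication by $\Gamma$.* They are stable under each $\dot s_i$ by definition. The matrices $s$ and $u^-(t)$, with $t\in R$, generate $\mathrm{SL}_2(R)$ as a monoid. So it remains to consider $g'=g\phi_i(u^-(t))$, with $g$ good and $t\in R$.

Since $\rho_i(g)=\rho_i(g\dot s_i)=1$, the norm in (R1) satisfies $\|\epsilon_1\|^2=\|\epsilon_2\|^2=\|\epsilon_1\wedge\epsilon_2\|$. Therefore
$$\|\epsilon_1\|=\operatorname{dist}(\epsilon_1,F\epsilon_2)\le\|\epsilon_1+t\epsilon_2\|\le\|\epsilon_1\|.$$
Thus $\rho_i(g')=1$, and $h(g')=0$ by (1). Moreover $g'\dot w_0\in g\dot w_0U(F)$, so $h(g'\dot w_0)=0$. By Step 1, $g'$ is good.

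All elements of $g_0\Gamma$ are now good, so $h$ vanishes on them. ∎

**Corollary 3.2.2.** *Let $X$ be a smooth model with metric $N$. Suppose there is a round system for which $g\mapsto N(gv)^2/\rho_o(g)$ is $o$-invariant. Then $X\simeq Y_R$.*

*Proof.* Consider the function $\gamma\mapsto N(g_0\gamma v)$ on $\Gamma$. For $i\ne o$ it is right invariant under $\phi_i(\mathrm{SL}_2(R))$, since that group fixes $v$. For $i=o$ the same holds by the hypothesis, since $\rho_o=1$ on $g_0\Gamma$. The function is therefore constant.

By the Iwasawa decomposition, $\hat Y=F^*\cdot\Gamma v$. Hence $N\circ g_0$ is proportional to $N_{\rm st}$, and Lemma 2.2.1 applies. ∎

# 4. The rigidity theorem

## 4.1. The setup

Fix a smooth model $X$ with metric $N$. Let $J=(i_1,\dots,i_l)$ be a subdiagram of type $A_l$ beginning at $i_1=o$.

The $P_J$-orbit of $[v]$ is a Schubert variety isomorphic to $\mathbb P^l$. The weight of $v$ restricts to the first fundamental weight of $\mathrm{SL}_{l+1}$, so this orbit is a linear subspace $\mathbb P(E_J)\subset Y_F$. The space $E_J$ is a standard module for $J$, with basis
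$$v_0=v,\qquad v_m=\dot s_{i_m}v_{m-1}.$$

By Corollary 2.3.2, $\|z\|_g=N(gz)$ is a norm on $E_J$ for each $g$. Lemma 3.1.1 then provides functions $\rho_j$ for $j\in J$, which do not change when $J$ is prolonged. Furthermore $N(gv)^2/\rho_o(g)=d_0(g)d_1(g)$ is $o$-invariant.

By Corollary 3.2.2, *to prove $X\simeq Y_R$ it suffices to include this $\rho_o$ in a round system.*

## 4.2. Simply laced case

Suppose $G$ is simply laced. Its diagram is a tree, so each node $j$ is joined to $o$ by a unique path $J=(i_1=o,\dots,i_l=j)$. Section 4.1 thus defines every $\rho_j$, and (R0) and (R1) hold. For condition (R2) on a pair $(i,j)$ there are three cases.

1. The node $i$ lies on $J$ or is adjacent to $j$. Then $i$ and $j$ lie on one path from $o$, and Lemma 3.1.1 applies.
2. The node $i$ is neither on $J$ nor adjacent to it. Then $\phi_i(\mathrm{SL}_2)$ fixes $v$ and commutes with every $\dot s_{i_m}$. It fixes $E_J$ pointwise, so $\rho_j$ is $i$-invariant, as required.
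3. The node $i$ is off $J$ and adjacent to a unique $i_m$, with $m<l$. Again we must show that $\rho_j$ is $i$-invariant.

Assume we are in the third case, and put
$$J'=(i_1,\dots,i_m,i),\quad E=\operatorname{span}(v_0,\dots,v_{m-1}),\quad C=\operatorname{span}(v_m,\dots,v_l),\quad A=F^2.$$
The nodes $i_{m+1},\dots,i_l$ give a subgroup $\mathrm{SL}(C)\subset G$. It commutes with $\phi_i(\mathrm{SL}_2)$, and both groups fix $E$ pointwise. Define a bilinear map $A\times C\to V_F$ by $a\cdot c=a_1c+a_2\dot s_ic$. Then
$$\phi_i(x)c=(x\epsilon_1)\cdot c.\tag{3}$$
For $c=v_m$ this holds in the standard module $E_{J'}$, and the general case follows by applying $\mathrm{SL}(C)$.

Consequently, for nonzero $a$ and $c$, the spaces $E\oplus A\cdot c$ and $E\oplus a\cdot C$ are translates of $E_{J'}$ and $E_J$. In particular they lie in the cone over $Y$. The same is true over any extension of $F$.

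**Lemma 4.2.1.** *Fix $g\in G(F)$, and for nonzero $a\in A$ and $c\in C$ set*
$$\delta(a,c)=\min_{z\in E}N\big(g(a\cdot c+z)\big).$$
*Then $\delta$ is the product of a function of $a$ and a function of $c$.*

*Proof.* Changing the identification $X_F=Y_F$ by $g$, we may assume $g=1$.

*A vector bundle separating the two rulings.* The linear spaces
$$\Pi=\mathbb P(E_{J'}),\qquad \Pi'=\mathbb P(\operatorname{span}(v_0,\dots,v_{m+1}))$$
are distinct Schubert varieties of dimension $m+1$. The opposite Schubert variety $\Omega$ dual to $\Pi$ meets $\Pi$ transversally in one point and misses $\Pi'$. Since $X$ is regular and projective, the structure sheaf of the closure of $\Omega$ has a finite resolution by vector bundles on $X$. The alternating sum of their Euler characteristics is $1$ on $\Pi$ and $0$ on $\Pi'$. So some vector bundle $\mathcal F$ on $X$ satisfies
$$\chi(\Pi,\mathcal F)\ne\chi(\Pi',\mathcal F).$$

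*Its determinant of cohomology.* Let $\Sigma=\mathbb P(A)\times\mathbb P(C)$. For $t=([a],[c])$ put $E_t=E\oplus F(a\cdot c)$. The spaces $\mathbb P(E_t)$ form a projective bundle $\varpi:\mathcal P\to\Sigma$, with a morphism $f:\mathcal P\to X_F$. Fix an isomorphism
$$\lambda:=\det R\varpi_*f^*\mathcal F\simeq\mathcal O_\Sigma(q,q').$$
Over the line $\mathbb P(A)\times\{[v_m]\}$, the bundle $\mathcal P$ is the blow-up of $\Pi$ along $\mathbb P(E)$. Pulling back to this blow-up preserves Euler characteristics. Riemann–Roch on the line therefore gives $\chi(\Pi,\mathcal F)=q+r$, where $r$ is the rank of the complex $R\varpi_*f^*\mathcal F$. The line $\{[\epsilon_1]\}\times\mathbb P(\operatorname{span}(v_m,v_{m+1}))$ likewise gives $\chi(\Pi',\mathcal F)=q'+r$. Hence $q\ne q'$.

*A metric on $\lambda$.* For $t\in\Sigma(F)$, let $\Lambda_t$ be the unit ball of $N$ in $E_t$. Corollary 2.3.2 gives a morphism $f_t:\mathbb P(\Lambda_t)\to X$, and hence a lattice
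$$\det R\Gamma(\mathbb P(\Lambda_t),f_t^*\mathcal F)\subset\lambda_t.$$
Let $\Phi(a,c)$ be the absolute value of $a^{\otimes q}\otimes c^{\otimes q'}\in\lambda_t^{-1}$ with respect to the dual lattice.

*Comparison along each ruling.* Fix $c$, and let $\Lambda$ be the unit ball of $N$ in $E\oplus A\cdot c$. Its image $\bar\Lambda=\Lambda/(\Lambda\cap E)$ in $A$ is the unit ball of the norm $\delta(\,\cdot\,,c)$.

Taking preimages in $\Lambda$ of lines in $\bar\Lambda$ extends the restriction of $\mathcal P$ over $\mathbb P(A)\times\{[c]\}$ to a projective bundle over the $R$-scheme $\mathbb P(\bar\Lambda)$. This bundle maps to $X$ through $\mathbb P(\Lambda)$. Over the $R$-point extending $t=([a],[c])$ it is $\mathbb P(\Lambda\cap E_t)=\mathbb P(\Lambda_t)$, and the map to $X$ is $f_t$.

By base change, our lattices in the $\lambda_t$ are the fibres of one line bundle on $\mathbb P(\bar\Lambda)$. This line bundle has degree $q$, so it is isomorphic to $\mathcal O(q)$. On the generic fibre the isomorphism agrees with the one fixed above up to a scalar. The absolute value of $a$ in $\mathcal O_{\mathbb P(\bar\Lambda)}(-1)$ is $\delta(a,c)$, so
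$$\Phi(a,c)=\kappa(c)\,\delta(a,c)^q$$
with $\kappa(c)>0$ independent of $a$. The same argument in $E\oplus a\cdot C$ gives
$$\Phi(a,c)=\kappa'(a)\,\delta(a,c)^{q'}.$$
Thus $\delta(a,c)^{q-q'}=\kappa'(a)/\kappa(c)$. Since $q\ne q'$, the Lemma follows. ∎

**Proposition 4.2.2.** *If $G$ is simply laced, then $X\simeq Y_R$.*

*Proof.* Only the third case of (R2) remains. By (3), the norm induced by $\|\cdot\|_{g\phi_i(x)}$ on $E_J/E=C$ is $\delta(x\epsilon_1,\cdot\,)$. By the Lemma, it is independent of $x$ up to a constant factor. Since $l-1\ge m$, the ratio $\rho_j=d_{l-1}/d_l$ is computed from this norm, and a constant factor does not affect it. So $\rho_j$ is $i$-invariant, and the $\rho_j$ form a round system. ∎

## 4.3. Lagrangian case

Let $G=\mathrm{GSp}_{2n}$ with $n\ge2$, and let $o=n$. Write $\langle\ ,\ \rangle$ for the symplectic form and $\nu$ for the similitude character. The Borel subgroup stabilises the standard flag in the Lagrangian $L_0=\operatorname{span}(e_1,\dots,e_n)$. We identify $\hat Y$ with the set of nonzero decomposable Lagrangian $n$-vectors, and write $N_n=N$.

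Let $\xi$ be a nonzero decomposable $(n-1)$-vector, representing an isotropic subspace $K$. By Corollary 2.3.2, $b\mapsto N_n(\xi\wedge b)$ is a norm on the plane $K^\perp/K$. Define $N_{n-1}(\xi)>0$ by requiring the area of $b\wedge b'$ for this norm to be
$$N_{n-1}(\xi)^2\,|\langle b,b'\rangle|.$$

**Lemma 4.3.1.** *For each isotropic subspace $I$ of dimension $n-2$, there are a norm $\|\cdot\|$ on $I^\perp/I$ and a norm $N_{n-2}$ on the line $\det I$ such that*
$$N_n(\eta\wedge a\wedge b)=N_{n-2}(\eta)\,\|a\wedge b\|,\qquad N_{n-1}(\eta\wedge a)=N_{n-2}(\eta)\,\|a\|$$
*for nonzero $\eta\in\det I$ and independent $a,b\in I^\perp/I$ with $\langle a,b\rangle=0$.*

*Proof.* The tautological bundle $\mathcal S$ on $Y_F$ satisfies $c(\mathcal S)c(\mathcal S^\vee)=1$, so $c_1(\mathcal O(1))^2=2c_2(\mathcal S)$. By specialisation, $c_1(\mathcal L)^2$ is divisible by $2$ in $A^2(X_0)$. Every subvariety of $X_0$ of dimension at least two therefore has even degree.

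The Lagrangians containing $I$ form a smooth three-dimensional quadric $Z=\mathrm{LG}(I^\perp/I)$. By Lemma 2.3.1, its normalised closure $\mathcal Z$ is a quadric in $\mathbb P^4_R$. If $\mathcal Z_0$ were singular, it would be a cone over a quadric surface and would contain a plane. The image of that plane under the finite map to $X_0$ would be a surface of degree one, which is impossible.

So $\mathcal Z$ is smooth, and hence isomorphic to $\mathrm{LG}(2,4)_R$. Automorphisms of $\mathrm{LG}(2,4)_F$ come from $\mathrm{GSp}_4(F)$. It follows that $\mathcal Z$, as a model of $Z$, is the Lagrangian Grassmannian of a lattice $\Lambda\subset I^\perp/I$ on which the symplectic form is $\beta$ times a perfect form, for some $\beta\in F^*$.

Let $\|\cdot\|$ be $|\beta|^{1/2}$ times the maximum norm in a basis of $\Lambda$. The pullback of $\mathcal L$ to $\mathcal Z$ is the Plücker bundle. Hence $N_n(\eta\wedge a\wedge b)$ is proportional to $\|a\wedge b\|$, and the factor defines $N_{n-2}(\eta)$.

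For the second formula, note that a suitable multiple of $a$ belongs to a basis of $\Lambda$ which is symplectic for the perfect form. So the norm induced on $a^\perp/Fa$ has area $|\langle b,b'\rangle|$. By the first formula, $b\mapsto N_n(\eta\wedge a\wedge b)$ is $N_{n-2}(\eta)\|a\|$ times this induced norm. The definition of $N_{n-1}$ now gives the claim. ∎

**Proposition 4.3.2.** *If $Y=\mathrm{LG}(n,2n)$, then $X\simeq Y_R$.*

*Proof.* Let $L$ be a Lagrangian subspace. All vectors of $\Lambda^{n-1}L$ are decomposable, and any two lie in a common plane $\eta\wedge L$, with $\eta\in\Lambda^{n-2}L$ decomposable. By Lemma 4.3.1, $N_{n-1}$ is a norm on each such plane. It is therefore a norm on $\Lambda^{n-1}L$.

Now $\Lambda^{n-1}L_0$ is a standard module for $(n-1,n-2,\dots,1)$, with first basis vector $\xi_0=e_1\wedge\dots\wedge e_{n-1}$. Applying Lemma 3.1.1 to the norms $\|z\|_g=N_{n-1}(gz)$ gives $\rho_{n-1},\dots,\rho_1$. Section 4.1 gives $\rho_n$. It remains to check (R2) for pairs involving $n$.

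For $m=n-2,\,n-1,\,n$ put $\tau_m(g)=N_m(g(e_1\wedge\dots\wedge e_m))$. This function is $i$-invariant for all $i\ne m$.

The nonzero elements of $\Lambda^{n-1}L_0/F\xi_0$ are represented by $\eta\wedge e_n$, with $0\ne\eta\in\Lambda^{n-2}\operatorname{span}(e_1,\dots,e_{n-1})$. Write $\xi_0=\eta\wedge a$. By Lemma 4.3.1, the quotient norm is
$$\operatorname{dist}_g(\eta\wedge e_n,F\xi_0)=N_{n-2}(g\eta)\,\frac{\|ga\wedge ge_n\|}{\|ga\|}=N_{n-2}(g\eta)\,\frac{\tau_n(g)}{\tau_{n-1}(g)}.\tag{4}$$
The group $\phi_n(\mathrm{SL}_2)$ fixes every such $\eta$. Replacing $g$ by $g\phi_n(x)$ therefore changes the quotient norm only by a constant factor. For $j\le n-2$, the function $\rho_j$ is a ratio of distances in this quotient, so it is $n$-invariant.

Next, (4) with $\eta=e_1\wedge\dots\wedge e_{n-2}$ and the definition of $N_{n-1}$ give, respectively,
$$\rho_{n-1}=\frac{\tau_{n-1}^2}{\tau_{n-2}\,\tau_n},\qquad \rho_n=\frac{\tau_n^2}{|\nu|\,\tau_{n-1}^2}.$$
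In particular $\rho_n$ is $i$-invariant for $i\le n-2$.

Finally, $\langle\alpha_n,\alpha_{n-1}^\vee\rangle=-2$ and $\langle\alpha_{n-1},\alpha_n^\vee\rangle=-1$. The functions
$$\rho_n^2\rho_{n-1}^2=\frac{\tau_n^2}{|\nu|^2\,\tau_{n-2}^2},\qquad \rho_{n-1}^2\rho_n=\frac{\tau_{n-1}^2}{|\nu|\,\tau_{n-2}^2}$$
are respectively $(n-1)$-invariant and $n$-invariant. Hence the $\rho_i$ form a round system. ∎

## 4.4. Conclusion

We now drop the assumptions on the base ring.

**Theorem 4.4.1.** *Let $Y=G/P$ with $P$ a maximal reduced parabolic, and suppose that $Y$ is cominuscule or that $G$ is simply laced. Let $S$ be the spectrum of any discrete valuation ring, and let $X\to S$ be a smooth projective morphism with geometric generic fibre isomorphic to $Y$. Then $X$ is isomorphic to $Y\times S$ étale locally on $S$. In particular, the geometric special fibre is isomorphic to $Y$.*

*Proof.* The generic fibre becomes isomorphic to $Y$ over a finite extension of the fraction field. Extend the valuation to that field, enlarge the residue field to an algebraically closed one [EGA, $0_{\rm III}$, 10.3.1], and complete. This gives a faithfully flat morphism $\operatorname{Spec}R\to S$, with $R$ as in Section 1.4, such that $X_R$ is a smooth model of $Y$.

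If $G$ is simply laced, then $X_R\simeq Y_R$ by Proposition 4.2.2. The remaining cominuscule varieties are the Lagrangian Grassmannians and the odd-dimensional quadrics. Proposition 4.3.2 treats the former. For the latter, the special fibre is integral of degree two, so Lemma 2.3.1 applies with $Z=Y_F$ and $\mathcal Z=X_R$. It shows that $X_R$ is a smooth quadric over $R$, which is split. Thus $X_R\simeq Y_R$ in every case.

The $S$-scheme $\underline{\mathrm{Isom}}_S(Y\times S,X)$ therefore becomes isomorphic to $\underline{\mathrm{Aut}}(Y)$ over $R$. By faithfully flat descent it is smooth and surjective over $S$, so it has sections étale locally. ∎

**Corollary 4.4.2.** *Over an algebraically closed field of any characteristic, every cominuscule homogeneous variety is $d$-rigid for every $d>0$.* ∎
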